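\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\def\RR{\mathbb{R}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\ra{\rightarrow}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fpr}{fpr}
\DeclareMathOperator{\tr}{tr}

\title{Mapping class groups are residually alternating}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gilman proved in 1977 that the outer automorphism group of a free group of rank at least three is residually alternating. We prove the same for the mapping class group of every surface of genus at least three.
\end{abstract}

\maketitle

\section{Introduction}
A group is \textit{residually alternating} if each nontrivial element survives under some surjection onto a finite alternating group. Gilman \cite{Gil} showed that $\Out(F_r)$ has this property when $r \geq 3$. Mapping class groups are residually finite \cite{Gro}, but to our knowledge it has remained open whether the mapping class group of a given closed surface of genus at least three even has infinitely many alternating quotients. We prove the full analogue of Gilman's theorem.

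Throughout, $\Sigma$ is a connected oriented surface of genus $g\geq 2$ with $s \geq 0$ punctures, and $\Mod(\Sigma)$ is the group of orientation-preserving mapping classes that fix each puncture.

\begin{thm}[Main result]\label{main}
Let $g \geq 3$ and let $\Phi$ be a finite set of nontrivial elements of $\Mod(\Sigma)$. For every sufficiently large prime $n$ there is a surjection $\Mod(\Sigma) \ra A_m$, with $n \leq m \leq (n!)^{2g+s}$, whose kernel is disjoint from $\Phi$.

When $g=2$ the same holds for finite sets of noncentral elements, with target either $A_m$ or $\Sym(m)$.
\end{thm}

The closest earlier result is due to Dunfield and Thurston \cite[Theorem 7.4]{DT}. They fix a nonabelian finite simple group $Q$ and show that, once the genus is large in terms of $Q$, the mapping class group acts as the alternating group on each orbit of $Q$-covers. Roberts and Venkatesh \cite{RV} proved a counterpart for covers of the sphere with many branch points. Both results require the surface to grow with $Q$. For a fixed surface, Funar \cite{Fun} and Masbaum--Reid \cite{MR} obtained infinitely many simple quotients of Lie type from quantum representations. Funar and Lochak \cite{FL} used these representations to find simple characteristic quotients of surface groups. For the free group $F_2$, such quotients were found by Chen--Lubotzky--Tiep \cite{CLT}, and alternating ones by Hanany \cite{Han}. Theorem \ref{main} has the following consequences.

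\begin{cor}\label{cor}
When $g \geq 3$, every finite index subgroup and every nontrivial normal subgroup of $\Mod(\Sigma)$ is residually alternating. When $g \geq 2$, every nontrivial element of the closed surface group of genus $g$ survives in an alternating quotient whose kernel is invariant under all orientation-preserving automorphisms.
\end{cor}

Our use of $n$-cycles comes from the work of Abdalla and Brown \cite{AB} on 1-cylinder covers of the pillowcase. They study a degree $n$ cover by following its orbit under the braid group and recording whether the monodromy along a fixed curve is an $n$-cycle. From three $n$-cycles with trivial product they build orbits on which it always is. We apply the same test to covers of $\Sigma$, and find that alternating quotients come from orbits on which both outcomes occur in a strong sense.

To make this precise, call a finite set of nonseparating curves a \textit{generating system} if the Dehn twists about them generate $\Mod(\Sigma)$. The action of $\Mod(\Sigma)$ on covers is recalled before Lemma \ref{split}.

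\begin{thm}\label{criterion}
Let $n \geq 5$ be prime and let $X$ be a degree $n$ cover of $\Sigma$ that is not fixed by $\Mod(\Sigma)$. Suppose there are generating systems $\cG$ and $\cG'$ such that
\begin{enumerate}
\item the monodromy of $X$ along each curve of $\cG$ is an $n$-cycle or the identity;
\item the monodromy of $X$ along each curve of $\cG'$ is not an $n$-cycle.
\end{enumerate}
Let $M$ be any maximal subgroup containing the stabilizer of $X$, and let $\Lambda = \Mod(\Sigma)/M$. Then the image of $\Mod(\Sigma)$ in $\Sym(\Lambda)$ is isomorphic to $A_m$ or $\Sym(m)$, where $n \leq m \leq |\Lambda|$.

Moreover, a normal subgroup $N$ acts nontrivially on $\Lambda$ provided that
\begin{enumerate}
\item[(3)] for each $\beta \in \cG$ there is $\psi \in N$ such that the monodromy of $X$ along $\psi(\beta)$ is not an $n$-cycle.
\end{enumerate}
\end{thm}

The proof does not determine the orbit of $X$ or show that the action on it is primitive, which is why the genus can stay fixed. Instead, the $n$-cycle test splits a Dehn twist into two permutations with disjoint supports, and this splitting passes to every quotient of the orbit. We then apply a theorem of Burness and Guralnick \cite{BG}, which depends on the classification of finite simple groups.

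Two steps have precedents in genus one. Meiri and Puder \cite{MP} recognize alternating groups acting on Markoff triples by means of powers of twists with many fixed points. Hubert--Leli\`evre \cite{HL} and Weitze-Schmith\"usen \cite{WS} compare cusp widths at different points of an orbit of square-tiled surfaces to show that Veech groups are noncongruence.

\section{Background}
A \textit{curve} is an isotopy class of essential simple closed curves, and $T_\alpha$ is the Dehn twist about $\alpha$. We use the following standard facts from \cite[Chapters 1, 3, 4 and 5]{FM}. The group $\Mod(\Sigma)$ acts transitively on nonseparating curves, it has a generating system, and $fT_\alpha f^{-1} = T_{f(\alpha)}$. When $g \geq 3$ it is perfect and has trivial center.

The (possibly disconnected) degree $n$ covers of $\Sigma$ form the finite set
\[
\Omega_n = \Hom(\pi_1(\Sigma), \Sym(n))/\Sym(n),
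\]
which has at most $(n!)^{2g+s}$ elements. Permutations act on the right. The \textit{monodromy} of $X = [\rho]$ along a curve $\alpha$ is the permutation $\rho(\alpha)$, whose cycle type is well defined. As in \cite{AB}, it is an $n$-cycle exactly when $\alpha$ has connected preimage. A mapping class $f$ acts on $\Omega_n$ by $f\cdot[\rho] = [\rho \circ f_*^{-1}]$.

Let $n$ be prime. Choose an integer $e$ with $e \equiv 1 \pmod n$ and $e \equiv 0 \pmod{(n-1)!}$, and set
\[
U_\alpha = T_\alpha^{\,e}, \qquad V_\alpha = T_\alpha^{\,1-e},
\]
so that $T_\alpha = U_\alpha V_\alpha$.

\begin{lem}\label{split}
Let $\alpha$ be nonseparating and let $X \in \Omega_n$. If the monodromy of $X$ along $\alpha$ is an $n$-cycle or the identity, then $V_\alpha$ fixes $X$. If it is not an $n$-cycle, then $U_\alpha$ fixes $X$. In all cases $U_\alpha^n$ fixes $X$.
\end{lem}

\begin{proof}
There is a standard generating set $a_1, b_1, \dots$ of $\pi_1(\Sigma)$ such that $a_1$ represents $\alpha$, and $T_\alpha$ sends $b_1$ to $b_1a_1^{\pm 1}$ and fixes the other generators. So $T_\alpha^k$ fixes $X=[\rho]$ whenever $\rho(\alpha)^k = 1$. The first claim follows because $n$ divides $1-e$. Since $n$ is prime, a permutation that is not an $n$-cycle has order dividing $(n-1)!$, which gives the second. The third holds because $n!$ divides $en$.
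\end{proof}

For a permutation $x$ of a finite set, let $\fpr(x)$ be the proportion of points that it fixes. We need the following result of Burness and Guralnick \cite[Theorem 1 and Corollary 2]{BG}.

\begin{thm}\label{bg}
Let $G$ be a primitive permutation group on a finite set $\Lambda$. At least one of the following holds.
\begin{enumerate}
\item[(a)] Every element $x \in G$ of prime order $p$ has $\fpr(x) \leq 1/\sqrt{p+1}$.
\item[(b)] For some $m \geq 5$, $r \geq 1$ and $1 \leq k < m/2$ we have $A_m^r \leq G \leq \Sym(m) \wr \Sym(r)$, with the product action on $\Lambda = \Delta^r$, where $\Delta$ is the set of $k$-element subsets of $\{1, \dots, m\}$.
\end{enumerate}
\end{thm}

\begin{lem}\label{primitive}
Let $G$ be a primitive permutation group on a finite set $\Lambda$. Let $u, v \in G$ be nontrivial elements such that each point of $\Lambda$ is fixed by $u$ or by $v$. Suppose that $u$ has prime order $n \geq 5$ and that the conjugates of $uv$ generate $G$. Then $G$ is isomorphic to $A_m$ or $\Sym(m)$, where $n \leq m \leq |\Lambda|$.
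\end{lem}

\begin{proof}
Let $v'$ be a power of $v$ of prime order. Then $\fpr(u) + \fpr(v') \geq 1$. Since $1/\sqrt{6} + 1/\sqrt{3} < 1$, we are in case (b) of Theorem \ref{bg}.

We claim that $u$ and $v$ both lie in the base group $B = \Sym(m)^r$. The fixed points of an element outside $B$ all satisfy an equation $\lambda_j = h(\lambda_i)$ between two different coordinates, where $h$ is a permutation of $\Delta$. Such an element has $\fpr \leq 1/|\Delta| \leq 1/5$. Hence at least one of $u$ and $v$ lies in $B$. Call it $w = (w_1, \dots, w_r)$, call the other one $w'$, and choose $l$ with $w_l \neq 1$.

The element $w$ moves every point whose $l$th coordinate is moved by $w_l$, so $w'$ fixes all these points. They form a product set in which each factor has at least two elements. No equation $\lambda_j = h(\lambda_i)$ with $i \neq j$ holds throughout such a set. So $w' \in B$, proving the claim.

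Since $B$ is normal in the wreath product and contains $uv$, we get $G \leq B$. Then $G$ preserves the partition of $\Delta^r$ by the first coordinate, and primitivity forces $r=1$. Thus $G$ is $A_m$ or $\Sym(m)$, and $m \leq |\Delta| = |\Lambda|$. Finally $m \geq n$ because $G$ has an element of prime order $n$.
\end{proof}

The next lemma will let us arrange condition (3) of Theorem \ref{criterion}.

\begin{lem}\label{orbit}
If $N$ is a normal subgroup of $\Mod(\Sigma)$ that is not central, then every nonseparating curve $\beta$ has infinite $N$-orbit.
\end{lem}

\begin{proof}
A noncentral element of $N$ fails to commute with some twist in a generating system, so it moves a nonseparating curve. After conjugating we obtain $\phi \in N$ with $\beta' = \phi(\beta) \neq \beta$.

There is a curve $\delta$ with $i(\delta, \beta) = 0$ and $i(\delta, \beta') > 0$. Indeed, if $i(\beta, \beta') > 0$ take $\delta = \beta$. Otherwise $\beta'$ is an essential nonperipheral curve in the surface cut along $\beta$, and we take a curve in that surface crossing it. Now $T_\delta^k \phi T_\delta^{-k} \in N$ sends $\beta$ to $T_\delta^k(\beta')$. There are infinitely many such curves because $i(T_\delta^k(\beta'), \beta') = |k|\, i(\delta, \beta')^2$.
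\end{proof}

\section{Proofs of main theorems}

\begin{proof}[Proof of Theorem \ref{criterion}]
The action on $\Lambda$ is primitive and $|\Lambda| > 1$, so no point of $\Lambda$ is fixed by all of $\Mod(\Sigma)$. There is an equivariant surjection from the orbit of $X$ onto $\Lambda$. Let $x$ be the image of $X$.

Fix a nonseparating curve $\alpha$, and let $u$ and $v$ be the permutations of $\Lambda$ induced by $U_\alpha$ and $V_\alpha$. By Lemma \ref{split}, each cover in the orbit of $X$ is fixed by $U_\alpha$ or by $V_\alpha$. Hence each point of $\Lambda$ is fixed by $u$ or by $v$. Also $u^n=1$. The conjugates of $uv$ generate the image of $\Mod(\Sigma)$, since $uv$ is the image of $T_\alpha$. By Lemma \ref{primitive}, the first assertion follows once we show that $u$ and $v$ are nontrivial.

Suppose $u = 1$. For every nonseparating $\beta$, the element $U_\beta$ is conjugate to $U_\alpha$, so $T_\beta$ and $V_\beta$ act in the same way on $\Lambda$. By (1) and Lemma \ref{split}, $T_\beta$ then fixes $x$ for all $\beta \in \cG$. These twists generate $\Mod(\Sigma)$, a contradiction. Likewise, if $v = 1$ then $T_\beta$ and $U_\beta$ act in the same way on $\Lambda$. By (2), $T_\beta$ then fixes $x$ for all $\beta \in \cG'$, again a contradiction.

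Now suppose that $N$ satisfies (3) and acts trivially on $\Lambda$. Let $\beta \in \cG$ and take $\psi$ as in (3). Then $U_{\psi(\beta)} = \psi U_\beta \psi^{-1}$ fixes $X$. As $\psi$ acts trivially on $\Lambda$, it follows that $U_\beta$ fixes $x$. By (1), $V_\beta$ fixes $x$ too. So $T_\beta$ fixes $x$ for all $\beta \in \cG$, which is impossible.
\end{proof}

It remains to construct covers. We begin with free groups, using the familiar method of completing a labelled graph to a permutation action (see for example Wilton \cite{Wil}). Part (b) below produces triples of $n$-cycles with trivial product, like those of \cite{AB}, subject to finitely many extra constraints.

\begin{lem}\label{free}
Let $F$ be free on $x_1, \dots, x_d$ with $d \geq 2$. Let $W \subset F$ be a finite nonempty set of nontrivial elements, none conjugate to a power of any $x_i$.
\begin{enumerate}
\item[(a)] For all large $n$ there is a homomorphism $\sigma: F \ra \Sym(n)$ such that each $\sigma(x_i)$ is an $n$-cycle and $\sigma(w)$ has a fixed point for each $w \in W$.
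\item[(b)] Suppose also that no element of $W$ is conjugate to a power of $x_1x_2$. Then for all large odd $n$ we may require in addition that $\sigma(x_1x_2)$ is an $n$-cycle.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that each $w \in W$ is cyclically reduced. Let $\Theta$ be a disjoint union of circles, one for each $w$, subdivided into directed edges labelled by the $x_i$ so as to spell $w$. Each vertex has at most one incoming and at most one outgoing edge with a given label. If $\Theta$ is a subgraph of the Schreier graph of $\sigma$, then every $\sigma(w)$ has a fixed point.

Let $y$ be one of the $x_i$, or in case (b) possibly $x_1x_2$. No closed path in $\Theta$ spells a positive power of $y$. Such a path would have no backtracking, so it would wrap around one of the circles. A power of $y$ would then be conjugate to a nonzero power of some $w \in W$. As $y$ is not a proper power, $w$ would be conjugate to a power of $y$.

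For (a), add isolated vertices to $\Theta$ until there are $n$ vertices. The edges labelled $x_i$ divide the vertices into disjoint directed segments, some of length zero. Join these end to end to form an $n$-cycle, and do this for each $i$.

For (b), first join the segments for $x_1$ and for $x_2$ without adding vertices. This gives two permutations $a$ and $b$ of the vertices of $\Theta$, each a single cycle. Call an edge \textit{new} if it is not in $\Theta$. There is a new $a$-edge and a new $b$-edge. Each cycle of $ab$ traces a closed path of alternating $a$-edges and $b$-edges, which we call a \textit{face}. Every $a$-edge and every $b$-edge lies on exactly one face, and by the second paragraph every face contains a new edge.

Given a new $a$-edge $p \ra p'$ and a new $b$-edge $q \ra q'$, we may add a vertex $z$ and replace them by
\[
p \xrightarrow{a} z \xrightarrow{a} p' \qquad \text{and} \qquad q \xrightarrow{b} z \xrightarrow{b} q'.
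\]
This move preserves $\Theta$, and $a$ and $b$ remain single cycles. The faces now run through $p \ra z \ra q'$ and $q \ra z \ra p'$. So if the two edges were on different faces, those faces merge, and if they were on the same face, it splits in two. In either case each face through $z$ contains new edges of both labels.

Perform the move once to obtain a face with new edges of both labels. Then merge the other faces into it one at a time. We reach a set of $n_0$ vertices on which $a$, $b$ and $ab$ are all $n_0$-cycles. The number $n_0$ is odd because $ab$ is an even permutation. Splitting the single face and merging it again adds two vertices, so we reach every odd $n \geq n_0$. Finally, complete $x_3, \dots, x_d$ as in (a).
\end{proof}

For a closed surface we reduce to a free group by twisting and folding, an idea that goes back to Baumslag \cite{Bau}.

\begin{lem}\label{covers}
There is a finite set $\cE$ of nonseparating curves on $\Sigma$ with the following property. Let $\cD$ be a finite nonempty set of nonseparating curves, none of which belongs to $\cE$. Then for all large odd $n$ there are a degree $n$ cover $X$ and a generating system $\cG$ such that
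\begin{enumerate}
\item[(i)] $\cG \cap \cE$ is nonempty, and the monodromy along each of its curves is an $n$-cycle;
\item[(ii)] the monodromy along each curve of $\cG \setminus \cE$ is the identity;
\item[(iii)] the monodromy along each curve of $\cD$ has a fixed point.
\end{enumerate}
\end{lem}

\begin{proof}
\textit{The punctured case.} Suppose $s \geq 1$. Take $\cE = \cG$ to be the Humphries generating system for a punctured surface \cite[\S 4.4]{FM}. It consists of
\begin{itemize}
\item a chain $c_1, \dots, c_{2g}$;
\item $s-1$ disjoint curves, each meeting $c_{2g}$ once and missing the rest of the chain, which cut the complement of the chain into once-punctured disks;
\item a boundary component $c_0$ of a regular neighborhood of $c_1 \cup c_2 \cup c_3$.
\end{itemize}
The surface deformation retracts onto the union of the curves other than $c_0$, and their intersection pattern is a tree. Deleting one edge from each of these curves leaves a spanning tree of the union. This gives a free basis of $\pi_1(\Sigma)$ whose elements represent the curves other than $c_0$.

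The curves $c_0, c_1, c_3$ bound a pair of pants containing one of the two edges of $c_2$. Put that edge in the spanning tree. With suitable numbering and orientations, the basis elements $x_1$ and $x_2$ then represent $c_1$ and $c_3$, and $x_1x_2$ represents $c_0$.

A curve of $\cD$ is neither trivial nor a proper power in $\pi_1(\Sigma)$, and it is not homotopic to a curve of $\cE$. So it is not conjugate to a power of any $x_i$ or of $x_1x_2$. Lemma \ref{free}(b) now gives $X$.

\textit{The closed case.} Suppose $s=0$. Write $\Sigma$ as the double of a compact planar surface $P$ with boundary curves $\beta_0, \dots, \beta_g$, and let $r: \Sigma \ra P$ be the folding map. Take $\cE = \{\beta_0, \dots, \beta_g\}$. The group $F = \pi_1(P)$ has a free basis $x_1, \dots, x_g$ representing $\beta_1, \dots, \beta_g$.

The Lickorish generating system $\cL$ \cite[\S 4.4]{FM} consists of $\beta_1, \dots, \beta_g$ and the doubles of $2g-1$ arcs in $P$. These arcs join $\beta_i$ to $\beta_0$ for $1 \leq i \leq g$, and $\beta_i$ to $\beta_{i+1}$ for $1 \leq i < g$. The map $r$ sends the double of any arc to a null-homotopic loop.

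Let $\tau = T_{\beta_0} \cdots T_{\beta_g}$. We claim that for $\delta \in \cD$ and all large $k$, the loop $r(\tau^k\delta)$ is nontrivial and is not conjugate to a power of any $x_i$. Give the interior of $P$ a complete hyperbolic metric of finite area, and lift its holonomy to an embedding $F \subset \mathrm{SL}(2,\RR)$. All powers of the $x_i$ have trace $\pm 2$, so it suffices to show that $|\tr r(\tau^k\delta)| > 2$.

If $\delta$ is disjoint from the $\beta_j$, then it is fixed by $\tau$ and is a nonperipheral curve in one half of the double. So $r(\delta)$ is hyperbolic, as required.

Otherwise put $\delta$ in minimal position with the $\beta_j$. They cut it into $t \geq 2$ arcs, each of which folds to an essential arc of $P$. Let $w \in F$ represent $r(\delta)$, based at a crossing point. The lift of this loop to the universal cover of $P$, continued periodically, arrives in turn at boundary lines $L_1, \dots, L_t, L_{t+1} = wL_1$. Consecutive lines are distinct because the arcs are essential. The twist $\tau^k$ inserts $k$ turns around a boundary curve at each crossing, so $r(\tau^k \delta)$ is represented by
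\[
z_1^k z_2^k \cdots z_t^k\, w,
\]
where $z_j$ is a generator of the stabilizer of $L_j$ and does not depend on $k$.

Each $z_j$ is parabolic. Write $z_j = \pm(I + v_j\lambda_j)$, where $v_j$ is a column vector spanning its eigenline and $\lambda_j$ is a row vector with kernel $\RR v_j$. Then $z_j^k = \pm(I + k v_j \lambda_j)$. Up to sign, the trace of $r(\tau^k\delta)$ is therefore a polynomial in $k$ whose coefficient of $k^t$ is
\[
\lambda_1(v_2)\, \lambda_2(v_3) \cdots \lambda_{t-1}(v_t)\, \lambda_t(wv_1).
\]
Distinct boundary lines correspond to distinct parabolic fixed points, so no factor vanishes. The polynomial is nonconstant, which proves the claim.

Fix $k$ that works for all $\delta \in \cD$. Apply Lemma \ref{free}(a) to the elements $r(\tau^k\delta)$ to get $\sigma: F \ra \Sym(n)$. Let $X = [\sigma \circ r_* \circ \tau^k_*]$ and $\cG = \tau^{-k}(\cL)$. Since $\tau$ fixes each $\beta_j$, the system $\cG$ consists of $\beta_1, \dots, \beta_g$, whose monodromies are $n$-cycles, and of curves outside $\cE$ with trivial monodromy. This gives (i) and (ii), and (iii) holds by the choice of $\sigma$.
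\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In both cases of the theorem the elements of $\Phi$ are noncentral. Let $N_\phi$ be the normal closure of $\phi \in \Phi$, and let $\cE$ be as in Lemma \ref{covers}. By Lemma \ref{orbit}, for each $\phi \in \Phi$ and $\beta \in \cE$ we can choose a curve $\delta_{\phi,\beta} \notin \cE$ in the $N_\phi$-orbit of $\beta$. We can also choose a generating system $\cG'$ with no curve in $\cE$, by applying a high power of a pseudo-Anosov mapping class to any generating system. Let $\cD$ consist of $\cG'$ and all the curves $\delta_{\phi,\beta}$.

For each sufficiently large prime $n$, take $X$ and $\cG$ from Lemma \ref{covers}. Conditions (1) and (2) of Theorem \ref{criterion} hold by (i)--(iii). The monodromy of $X$ is an $n$-cycle along some nonseparating curves and not along others, so $X$ is not fixed by $\Mod(\Sigma)$. Condition (3) holds for each $N_\phi$: for $\beta \in \cG \cap \cE$ use the translate $\delta_{\phi, \beta}$, and for $\beta \in \cG \setminus \cE$ use $\beta$ itself.

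Theorem \ref{criterion} gives a surjection onto $A_m$ or $\Sym(m)$, with $n \leq m \leq |\Omega_n| \leq (n!)^{2g+s}$, that is nontrivial on every $N_\phi$. Its kernel therefore contains no element of $\Phi$. When $g \geq 3$ the group $\Mod(\Sigma)$ is perfect, so the target is $A_m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $H$ be a subgroup as in the first statement. It contains a nontrivial normal subgroup $N$ of $\Mod(\Sigma)$. Given $1 \neq \phi \in H$, apply Theorem \ref{main} to a set containing $\phi$ and a nontrivial element of $N$. Since $A_m$ is simple, $N$ maps onto it, and hence so does $H$.

For the second statement take $s=1$, and let $\pi$ be the closed surface group of genus $g$. Then $\Mod(\Sigma)$ is the group of orientation-preserving automorphisms of $\pi$, and $\pi$ sits inside it as the normal subgroup of point pushes \cite[\S 4.2 and \S 8.1]{FM}. A nontrivial element of $\pi$ is noncentral, so it survives in a quotient given by Theorem \ref{main}. The image of $\pi$ is a nontrivial normal subgroup, so it contains $A_m$. It equals $A_m$ because $\pi$ is generated by pushes of the form $T_\alpha T_{\alpha'}^{-1}$ with $\alpha$ and $\alpha'$ nonseparating, and conjugate twists have the same sign. The kernel of $\pi \ra A_m$ is normal in $\Mod(\Sigma)$, as required.
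\end{proof}

Because the maximal subgroup in Theorem \ref{criterion} is arbitrary, the proof bounds the degree $m$ without computing it. For the same reason it does not determine the sign of a Dehn twist, which is what would decide between $A_m$ and $\Sym(m)$ in genus two.

\textbf{Question:} For a fixed surface of genus at least three, which alternating groups are quotients of the mapping class group? Do all but finitely many occur?

\begin{thebibliography}{CLT}

\bibitem[AB]{AB} M. Abdalla and G. Brown, \emph{An infinite family of non-cyclic 1-cylinder pillowcase-tiled surfaces}, arXiv:2510.18255.

\bibitem[Bau]{Bau} G. Baumslag, \emph{On generalised free products}, Math. Z. \textbf{78} (1962).

\bibitem[BG]{BG} T. C. Burness and R. M. Guralnick, \emph{Fixed point ratios for finite primitive groups and applications}, Adv. Math. \textbf{411} (2022).

\bibitem[CLT]{CLT} W. Y. Chen, A. Lubotzky, and P. H. Tiep, \emph{Finite simple characteristic quotients of the free group of rank 2}, arXiv:2308.14302.

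\bibitem[DT]{DT} N. M. Dunfield and W. P. Thurston, \emph{Finite covers of random 3-manifolds}, Invent. Math. \textbf{166} (2006).

\bibitem[FM]{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[Fun]{Fun} L. Funar, \emph{Zariski density and finite quotients of mapping class groups}, Int. Math. Res. Not. (2013).

\bibitem[FL]{FL} L. Funar and P. Lochak, \emph{Profinite completions of Burnside-type quotients of surface groups}, Comm. Math. Phys. \textbf{360} (2018).

\bibitem[Gil]{Gil} R. Gilman, \emph{Finite quotients of the automorphism group of a free group}, Canad. J. Math. \textbf{29} (1977).

\bibitem[Gro]{Gro} E. K. Grossman, \emph{On the residual finiteness of certain mapping class groups}, J. London Math. Soc. (2) \textbf{9} (1974).

\bibitem[Han]{Han} L. Hanany, \emph{The Yang--Baxter equation and characteristic finite simple quotients of the free group of rank 2}, arXiv:2510.03210.

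\bibitem[HL]{HL} P. Hubert and S. Leli\`evre, \emph{Noncongruence subgroups in $\mathcal{H}(2)$}, Int. Math. Res. Not. (2005).

\bibitem[MR]{MR} G. Masbaum and A. W. Reid, \emph{All finite groups are involved in the mapping class group}, Geom. Topol. \textbf{16} (2012).

\bibitem[MP]{MP} C. Meiri and D. Puder, \emph{The Markoff group of transformations in prime and composite moduli}, with an appendix by D. Carmon, Duke Math. J. \textbf{167} (2018).

\bibitem[RV]{RV} D. P. Roberts and A. Venkatesh, \emph{Hurwitz monodromy and full number fields}, Algebra Number Theory \textbf{9} (2015).

\bibitem[WS]{WS} G. Weitze-Schmith\"usen, \emph{The deficiency of being a congruence group for Veech groups of origamis}, Int. Math. Res. Not. (2015).

\bibitem[Wil]{Wil} H. Wilton, \emph{Alternating quotients of free groups}, Enseign. Math. \textbf{58} (2012).

\end{thebibliography}

\end{document}
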